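# Exotic invariant measures for unipotent flows on convex cocompact hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the frame bundle of a convex cocompact hyperbolic 3-manifold, the Radon measures invariant under the horospherical group were classified by Roblin and Winter. Oh asked for the corresponding classification for a one-parameter unipotent group. We show that for a generic manifold, in the sense of Baire category, no classification of Ratner type exists. This holds in every deformation space of infinite-volume manifolds, including the acylindrical and quasifuchsian ones.

More precisely, a generic manifold carries *exotic measures*. These are conservative and ergodic, have the same support as the Burger–Roblin measure, and have no additional invariance. They accumulate on the Burger–Roblin measure and cannot be covered by countably many compact families.

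The proof is geometric. By twisting the bending lamination, we join two closed horocycles into one across a flat piece of the convex core boundary.

## 1. Introduction

This paper treats two problems about unipotent flows in infinite volume. Let $G=\mathrm{PSL}_2(\mathbb C)$, let $U<G$ be a one-parameter unipotent subgroup, and let $\Gamma<G$ be convex cocompact of infinite covolume. The first problem was posed by Oh [Oh1, Oh2]:

> (I) Classify the ergodic $U$-invariant Radon measures on $\Gamma\backslash G$.

Ratner's theorem [Ra] suggests a short list: measures on closed orbits of intermediate subgroups, and the Burger–Roblin measure. We show that for generic $\Gamma$ there is no such list.

Throughout, $M$ is a compact oriented 3-manifold with nonempty boundary, whose boundary components have genus at least two and whose interior has a convex cocompact hyperbolic metric. Let $CC(M)$ be the space of these metrics up to isotopy.

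**Theorem 1.1.** *For every $\Gamma$ in a residual subset of $CC(M)$, the space $\Gamma\backslash G$ carries uncountably many exotic measures. Moreover, the set of ergodic $U$-invariant Radon measures is not $\sigma$-compact.*

Exotic measures are defined below, and Theorem 1.3 gives a sharper statement. The last assertion rules out any classification by countably many families, each depending continuously on finitely many real parameters.

Our measures are limits of closed orbits in nearby manifolds. This raises the second problem:

> (II) Which measures are limits of closed $U$-orbits, when $\Gamma$ is allowed to vary?

If the convex core is bent along a multicurve, a horocycle may lie in a support plane that touches the core along a single closed geodesic, and be based at an end of that geodesic. Such a horocycle is closed, as are its parallel translates in the horosphere. We call their length measures *fold measures* (see §3), and fix one boundary component of $M$ on which to take the geodesics.

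**Theorem 1.2.** *Suppose the convex core of $\Gamma$ is bent along a multicurve, and let $\nu,\nu'$ be fold measures. Then there are groups $\Gamma_n\to\Gamma$, bent along multicurves, with fold measures $\nu_n\to\nu+\nu'$.*

Thus a single closed orbit can approximate two. Theorem 1.1 follows from this by a category argument.

**Unipotent flows in infinite volume.** Consider the Möbius maps
$$u_\zeta(z)=z+\zeta,\qquad v_s=u_{is},\qquad a_t(z)=e^tz,\qquad m_\theta(z)=e^{i\theta}z .$$
Put $N=\{u_\zeta:\zeta\in\mathbb C\}$, $U=\{u_t:t\in\mathbb R\}$ and $A=\{a_t\}$. These groups act on $\Gamma\backslash G$ on the right, and $AN$ normalizes $U$. If $\Lambda$ is the limit set, every $U$-orbit outside
$$\mathcal E=\{\Gamma g: g(\infty)\in\Lambda\}$$
is closed.

Suppose $\Lambda$ does not lie in a circle. By Roblin [Ro] and Winter [Wi], following Burger [Bu], the set $\mathcal E$ carries a unique $N$-invariant Radon measure up to scale. This is the *Burger–Roblin measure* $\mu^{\rm BR}$, and its support is $\mathcal E$. Mohammadi and Oh [MO1] proved that it is conservative and ergodic under $U$ when the critical exponent exceeds one; see also [MS]. By Bowen's theorem [Bo], this condition is generic when $\partial M$ is incompressible.

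**Exotic measures.** We call a $U$-invariant Radon measure $\mu$ *exotic* if

1. it is conservative and ergodic;
2. its support is $\mathcal E$;
3. it is singular to its translate $\mu b$, for every $b\in AN\setminus U$.

By (2) it does not live on a proper closed subset of $\mathcal E$. By (3) it is not a multiple of $\mu^{\rm BR}$, and its measure class is not preserved by the frame flow.

**Theorem 1.3.** *For every $\Gamma$ in a residual subset of $CC(M)$, there is a closed convex cone of $U$-invariant Radon measures on $\mathcal E$ which contains $\mu^{\rm BR}$, and in which a dense $G_\delta$ set consists of exotic measures.*

In particular, $\mu^{\rm BR}$ is a limit of exotic measures. By Hopf's ratio theorem, there are also dense $U$-orbits in $\mathcal E$ whose ratio averages converge, but not to $\mu^{\rm BR}$.

When $M$ is acylindrical, these groups come arbitrarily close to the one with totally geodesic core boundary. For that group, McMullen, Mohammadi and Oh [MMO] proved that all $U$-orbit closures are of Ratner type.

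**From exotic roofs to exotic measures.** The starting point is an idea of Torkaman and Zhang [TZ], who study closures of geodesic planes outside the convex core. They obtain *exotic roofs* as limits of support planes. Each step follows a leaf for a long time and then crosses a flat piece at a very small cost in bending. Their construction applies to laminations that are extremely well approximated by closed curves, and on the punctured torus they show that such laminations are generic.

We use the crossing to merge orbits. After many Dehn twists, a flat piece resembles an ideal triangle whose spikes spiral around the old bending curves. A horocycle based at one vertex runs across the other two spikes. If it meets them at the right depth, it copies one prescribed closed orbit at each, and stays far from the core in between. The main work is to make the two depths agree and to exclude all other returns to the core.

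**Questions.** Our results are generic, and leave the following open.

1. Does Ratner-type rigidity hold when the core is bent along a multicurve and $M$ is acylindrical?
2. Do exotic measures exist for Lebesgue almost every bending lamination?
3. For generic $\Gamma$, does the cone of Theorem 1.3 contain every $U$-invariant Radon measure on $\mathcal E$?

**Notes and references.** For further rigidity theorems for Radon measures, see [MO2, La, CK]. The closest earlier counterexample is due to Dal'Bo, Farre, Landesberg and Minsky [DFLM]. They construct a conservative horocycle-invariant measure singular to its geodesic translates. It lives on a proper minimal set, over a surface of infinite type. We know of no earlier example for a convex cocompact group.

Deducing generic properties of invariant measures from approximation by closed orbits is a classical method; see Sigmund [Si]. Category arguments also produce non-homogeneous horocycle behavior on strata of translation surfaces [CSW]. The use of farthest points in §3 is borrowed from convex geometry. Lemma 7.2 is a variant of the Kuratowski–Ulam theorem, as in [MT, Appendix A].

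**Outline of the paper.** Part I concerns closed orbits. We collect background in §2 and show in §3 that fold measures persist under deformation. We analyze twisted laminations in §4 and prove Theorem 1.2 in §5. Part II concerns their limits. We obtain the Burger–Roblin measure as a limit in §6, and prove Theorems 1.1 and 1.3 in §7.

# Part I: Gluing closed horocycles

## 2. Background on convex cores

In this section we fix notation and give a criterion for the convergence of orbit measures. Fix a component $S$ of $\partial M$.

**Deformation spaces.** We discard the closed, nowhere dense subset of $CC(M)$ where the limit set lies in a circle. Let $\mathcal D$ be the principal $G$-bundle over the rest, whose points are metrics together with a choice of holonomy $\rho:\pi_1M\to G$. We denote such a point by $\rho$, its image by $\Gamma_\rho$, and its limit set by $\Lambda_\rho$. A conjugation-invariant residual subset of $\mathcal D$ projects to a residual subset of $CC(M)$.

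We use the following three results.

**(D1)** If $\rho_n\to\rho$, then $\rho$ is conjugated to $\rho_n$ by homeomorphisms of the sphere converging to the identity [Ma]. Hence $\Lambda_{\rho_n}\to\Lambda_\rho$ in the Hausdorff metric, and a point of the domain of discontinuity lying over $S$ still does so for large $n$. Also, for each compact subset of $G$, only finitely many $\gamma$ have $\rho_n(\gamma)$ in that set for some $n$.

**(D2)** The bending lamination defines a map $\mathcal D/G\to\mathcal{ML}(\partial M)$ which is continuous [KS] and injective [DS]. By invariance of domain, it is a homeomorphism onto an open set.

**(D3)** On the set of structures bent along a given system of closed curves, the lengths of these curves are local coordinates [CS, Theorem A].

Call $\rho$ *rational* if its bending lamination is a weighted multicurve that is nonzero on $S$. Rational points are dense, by (D2).

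For $g\in G$ put $\Lambda(\rho,g)=g^{-1}\Lambda_\rho$. This set depends only on $\Gamma_\rho g$, and
$$\Lambda(\rho,gu_\zeta)=\Lambda(\rho,g)-\zeta,\qquad \Lambda(\rho,ga_tm_\theta)=e^{-t-i\theta}\Lambda(\rho,g).$$
We write $\mathbb C_+$ for the open upper half-plane.

**Support discs.** We recall some facts from [EM]. A *support disc* is an open round disc, disjoint from $\Lambda_\rho$, whose boundary contains at least two limit points. These points form its *contact set*.

Let $\rho$ be rational. The contact set of a support disc over $S$ is either the pair of endpoints of a bending line, or the ideal boundary of a flat piece. In the second case it is a Cantor set. Distinct boundary lines of a flat piece have no common endpoint.

Let $B$ be a bending line over $S$, of weight $w\in(0,\pi)$, with adjacent flat pieces $F^+$ and $F^-$. Choose $f\in G$ so that $f(0),f(\infty)$ are the endpoints of $B$ and $f(\mathbb C_+)$ is the support disc of $F^+$. For a suitable sign $\sigma$, the support discs touching both endpoints are
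$$fm_{\sigma\theta}(\mathbb C_+),\qquad 0\le\theta\le w. \tag{2.1}$$
The values $\theta=0$ and $\theta=w$ give the discs of $F^+$ and $F^-$. The other discs touch only the two endpoints. The set $\Lambda(\rho,f)$ is invariant under $a_\ell$, where $\ell$ is the length of the bending curve.

**Lemma 2.1.** *A support disc that touches one endpoint of $B$ belongs to the family (2.1).*

*Proof.* We may assume the endpoint is $f(\infty)$. In the coordinate given by $f$, the disc is a half-plane $\{\operatorname{Im}(e^{-i\theta}z)>d\}$, and $d\ge0$ because $0$ is a limit point. If $d>0$, multiplying a finite contact point by $e^\ell$ gives a limit point inside the half-plane. So $d=0$. ∎

**Orbit measures.** To compare different groups, we identify Radon measures on $\Gamma_\rho\backslash G$ with left $\Gamma_\rho$-invariant Radon measures on $G$, and use the weak-$*$ topology. For $\varphi\in C_c(G)$ put
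$$\Phi_\rho(g)=\sum_{\gamma\in\pi_1M}\varphi(\rho(\gamma)g),\qquad \nu(\rho,g)(\varphi)=\int_{\mathbb R}\Phi_\rho(gu_t)\,dt .$$

Suppose $\rho_n\to\rho$. By (D1), $\Phi_{\rho_n}\to\Phi_\rho$ locally uniformly. For $g\in\operatorname{supp}\varphi$, the sets $\Lambda(\rho_n,g)$ have spherical diameter bounded below, so they all meet a fixed bounded subset of $\mathbb C$. Hence there is $R_\varphi$ such that, for all $n$, $g$ and $\zeta$,
$$\Phi_{\rho_n}(gu_\zeta)\ne0\ \Longrightarrow\ \operatorname{dist}(\zeta,\Lambda(\rho_n,g))\le R_\varphi. \tag{2.2}$$

**Lemma 2.2.** *Let $\rho_n\to\rho$ and $g_n\in G$. Let $t_n^1,\dots,t_n^k$ be real numbers whose mutual distances tend to infinity. Suppose that:*

*(a) $g_nu_{t_n^i}\to y_i$, after left multiplication by suitable elements of $\Gamma_{\rho_n}$;*

*(b) for each $R$ there is $R'$ such that, for large $n$, every $z\in\Lambda(\rho_n,g_n)\cap\mathbb C$ with $|\operatorname{Im}z|\le R$ lies within $R'$ of some $t_n^i$.*

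*Then $\nu(\rho_n,g_nv_s)\to\sum_i\nu(\rho,y_iv_s)$ for every $s\in\mathbb R$.*

*Proof.* Let $\varphi\ge0$. By (2.2) and (b), if $T$ is large enough, then for large $n$
$$\nu(\rho_n,g_nv_s)(\varphi)=\sum_i\int_{-T}^{T}\Phi_{\rho_n}(g_nu_{t_n^i}v_su_t)\,dt .$$
By (a), this tends to $\sum_i\int_{-T}^T\Phi_\rho(y_iv_su_t)\,dt$. That limit is therefore independent of $T$, and we may let $T\to\infty$. ∎

## 3. Fold measures and their persistence

In this section we define fold measures, and show that each one can be approximated in every nearby rational structure.

Let $\rho$ be rational. In the notation of (2.1), a *fold frame* is an element
$$g=fm_{\sigma\theta}a_t,\qquad 0<\theta<w,\quad t\in\mathbb R .$$
We call $\theta$ its *angle from $F^+$*. Equivalently, $g(\mathbb C_+)$ is a support disc over $S$ with contact set $\{g(0),g(\infty)\}$. Since the limit set avoids all the discs (2.1),
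$$\operatorname{Im}z\le-\eta|z|\quad\text{for all }z\in\Lambda(\rho,g)\cap\mathbb C,\qquad \eta=\min\{\sin\theta,\sin(w-\theta)\}. \tag{3.1}$$

A *fold measure* is a measure $\nu(\rho,gv_s)$, where $g$ is a fold frame and $s\in\mathbb R$. By (2.2) and (3.1),
$$\nu(\rho,gv_s)(\varphi)=O(1+|s|), \tag{3.2}$$
so it is a Radon measure on a closed orbit. It depends continuously on $(\theta,t,s)$, by Lemma 2.2.

**Proposition 3.1.** *Let $g$ be a fold frame for $\rho$, and let $\rho_n\to\rho$ be rational. For large $n$ there are fold frames $g_n$ for $\rho_n$ such that $\nu(\rho_n,g_nv_s)\to\nu(\rho,gv_s)$ for every $s$.*

*Proof.* It suffices to find, for each fixed $R>1$, fold frames $g_n\to g$ such that, for large $n$,
$$\operatorname{Im}z\le-\min\{\eta|z|/3,\ R\}\quad\text{for all finite }z\in\Lambda(\rho_n,g_n)\text{ with }|z|\ge2. \tag{3.3}$$
Indeed, we can then let $R$ grow slowly with $n$ and apply Lemma 2.2.

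Let $\iota(z)=-1/z$, and put $Z=\iota\Lambda(\rho,g)$ and $Z_n=\iota\Lambda(\rho_n,g)$. The set $Z$ contains $0$ and also satisfies (3.1). Put $\epsilon=1/(5R)$, $p=-i\epsilon$ and $\Delta=\{|\zeta|\le\eta\epsilon\}$. For $\zeta\in Z\cap\Delta$,
$$|\zeta-p|^2=\epsilon^2+2\epsilon\operatorname{Im}\zeta+|\zeta|^2\le\epsilon^2-\eta\epsilon|\zeta| .$$
So $0$ is the unique point of $Z\cap\Delta$ farthest from $p$.

Let $\zeta_n$ be a point of $Z_n\cap\Delta$ farthest from $p$. Then $\zeta_n\to0$ and $\epsilon_n=|\zeta_n-p|\to\epsilon$. Let $\psi_n\to\mathrm{id}$ be the Euclidean motion with $\psi_n(0)=\zeta_n$ and $\psi_n(-i\epsilon_n)=p$. Put $h_n=g\iota\psi_n\iota$. Then $h_n\to g$, and $\Lambda(\rho_n,h_n)=\iota\psi_n^{-1}Z_n$ contains $\infty$.

Let $n$ be large and let $z\in\Lambda(\rho_n,h_n)$ be finite.

- If $|z|\ge2/(\eta\epsilon)$, then $\psi_n\iota(z)\in Z_n\cap\Delta$. Hence $|\iota(z)+i\epsilon_n|\le\epsilon_n$, which says that $\operatorname{Im}z\le-1/(2\epsilon_n)\le-2R$.
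- If $1\le|z|\le2/(\eta\epsilon)$, then $\operatorname{Im}z\le-\eta|z|/2$, by (3.1) and Hausdorff convergence.

These sets also contain points tending to $0$. So $\operatorname{Im}z$ attains its maximum on $\Lambda(\rho_n,h_n)\cap\mathbb C$, at a point $z_n$, and $z_n\to0$ by (3.1). The frames $g_n=h_nu_{z_n}$ converge to $g$ and satisfy (3.3).

Finally, $g_n(\mathbb C_+)$ is a support disc touching $g_n(0)$ and $g_n(\infty)$. It contains $g(i)$, so it lies over $S$ by (D1). By (3.3), the point $g_n(\infty)$ is isolated in the contact set. The contact set is therefore not a Cantor set, and $g_n$ is a fold frame. ∎

## 4. Twisted laminations and spiralling support discs

In this section we approximate a rational structure by twisting a transverse multicurve. We then show that the new support discs rotate through the family (2.1) at a constant speed.

### 4.1. Twisting

Let $\rho$ be rational, with bending lamination $\lambda$, and write $\lambda|_S=\sum_jw_jc_j$. Let $Q$ be a multicurve on $S$ with positive integer weights, such that $q_j=i(Q,c_j)>0$ for all $j$.

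Choose a direction, left or right, for each $c_j$. Let $\tau_n$ be the product over $j$ of
$$K_{j,n}=\lfloor nw_j/q_j\rfloor$$
Dehn twists about $c_j$ in the chosen direction. Let $\lambda_n$ equal $\frac1n\tau_n(Q)$ on $S$ and $\lambda$ elsewhere. The standard estimate for intersection numbers under twisting [Iv, Lemma 4.2] gives $\lambda_n\to\lambda$. By (D2), for large $n$ there are rational $\rho_n\to\rho$ with bending laminations $\lambda_n$. Every bending line of $\rho_n$ over $S$ has weight at least $1/n$.

The lifts of the $c_j$ to the universal cover of $S$ are called *walls*. Walls and their complementary regions map to bending lines and flat pieces of $\rho$, which we denote by the same letters. Fix a region $F$, and let $\tilde\tau_n$ be the lift of $\tau_n$ that is the identity on $F$ away from the walls. If $L$ is a lift of a component of $Q$, then $\tilde\tau_n(L)$ determines a bending line $L_n$ of $\rho_n$.

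**Lemma 4.1.** *Suppose the oriented line $L$ leaves $F$ through a wall $B$ over $c_j$, and next crosses the wall $B'$. Let $\gamma$ be the generator of the stabilizer of $B$ such that $\tilde\tau_n$ acts as $\gamma^{-K_{j,n}}$ on the region beyond $B$. Let $x_n$ be the forward endpoint of $L_n$. Then $x_n$ tends to the repelling fixed point of $\rho(\gamma)$, and $\rho_n(\gamma)^{K_{j,n}}x_n$ tends to an endpoint of $B'$.*

*Proof.* Let $\beta$ generate the stabilizer of $L$, translating forward. Let $B_1=B,\ B_2=B',\dots$ be the walls crossed by $L$, so that $\beta B_i=B_{i+k}$ for some $k$. Beyond $B_i$, the map $\tilde\tau_n$ acts as $\gamma_1^{K^1}\cdots\gamma_i^{K^i}$. Here $\gamma_i$ generates the stabilizer of $B_i$, $\gamma_1=\gamma^{-1}$, and each exponent $K^i$ is the corresponding twisting number, which tends to infinity. So $x_n$ is the attracting fixed point of
$$\rho_n(\gamma_1^{K^1}\cdots\gamma_k^{K^k}\beta).$$

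Let $P_i$ be the attracting fixed point of $\rho(\gamma_i)$. Since $B_i$ and $B_{i+1}$ bound a common flat piece, $P_{i+1}$ is not an endpoint of $B_i$. Take a small closed disc around $P_1$. The map $\rho_n(\beta)$ sends it near $P_{k+1}$. Then $\rho_n(\gamma_k)^{K^k}$ shrinks it towards $P_k$, and so on down to $P_1$. Hence $x_n$ lies in the disc for large $n$, and $x_n\to P_1$. Omitting the last map gives $\rho_n(\gamma_1)^{-K^1}x_n\to P_2$. ∎

We say that $L$ *turns towards* the endpoint $\lim x_n$ of $B$. It turns towards the other endpoint if we reverse the twists about $c_j$, or if we cross $B$ from the other side.

### 4.2. Spiralling

Keep the notation $B,F^\pm,f,w,\sigma$ of (2.1). Let $\gamma$ generate the stabilizer of $B$, with $f(0)$ repelling. Let $\rho_n\to\rho$, and let $\ell_n$ be the translation length of $\rho_n(\gamma)$.

**Lemma 4.2.** *Let $h_n\to h$ in $G$, with $h_n(\mathbb C_+)$ disjoint from $\Lambda_{\rho_n}$. Let $K_n$ be integers with $K_n/n$ tending to a positive limit. Suppose that $h(\infty)$ is an ideal point of $F^+$, that $\rho_n(\gamma)^{K_n}h_n(0)$ tends to an ideal point of $F^-$, and that neither point is an endpoint of $B$.*

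*Then there is $r\in\mathbb R$ with the following property. Let $0<\theta<w$ and $t\in\mathbb R$. Let $j_n\in\mathbb Z$ and $T_n\in\mathbb R$ satisfy*
$$j_n/K_n\to\theta/w,\qquad T_n-j_n\ell_n\to r-t .$$
*Then:*

*(1) $\rho_n(\gamma)^{j_n}h_na_{-T_n}\to fm_{\sigma\theta}a_t$;*

*(2) there is $\eta'>0$ such that, for large $n$, every $z\in\Lambda(\rho_n,h_na_{-T_n})$ with $1\le|z|\le n^2$ satisfies $\operatorname{Im}z\le-\eta'|z|$.*

*Proof.* Choose $f_n\to f$ so that $f_n^{-1}\rho_n(\gamma)f_n$ is multiplication by $\kappa_n=e^{\ell_n+i\alpha_n}$, with $\alpha_n\to0$. Put $\psi_n=f_n^{-1}h_n$ and $\omega_n=\psi_n(0)$. By hypothesis $\kappa_n^{K_n}\omega_n$ has a finite nonzero limit, so $\omega_n\to0$.

The disc $h(\mathbb C_+)$ misses $\Lambda_\rho$. It touches $f(0)$ and a further ideal point of $F^+$. By Lemma 2.1 it equals $f(\mathbb C_+)$. Hence $\psi_n'(0)\to e^r$ for some real $r$.

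For any sequence $j_n\to\infty$, we have locally uniformly in $z$
$$\kappa_n^{j_n}\psi_n(e^{-j_n\ell_n}z)=\kappa_n^{j_n}\omega_n+e^{r+ij_n\alpha_n}z+o(1). \tag{4.1}$$
Each map on the left sends $\mathbb C_+$ to a disc disjoint from $\Lambda(\rho_n,f_n)$.

Suppose $j_n\le K_n$. Any limit of the maps (4.1) is affine. It sends $0$ either to $0$ or to an ideal point of $F^-$. So the image of $\mathbb C_+$ is a support disc touching $\infty$, and Lemma 2.1 applies. It follows that $\sigma j_n\alpha_n$ accumulates only on $[0,w]+2\pi\mathbb Z$. This also holds for bounded $j_n$. For $j_n=K_n$ the limiting disc is that of $F^-$, so $\sigma K_n\alpha_n\to w$ modulo $2\pi$.

As $j$ runs from $0$ to $K_n$, the number $\sigma j\alpha_n$ starts at $0$ and moves in steps of size $o(1)$. It cannot cross the gaps in $[0,w]+2\pi\mathbb Z$. Therefore $\sigma K_n\alpha_n\to w$ in $\mathbb R$.

Now let $j_n/K_n\to\theta/w$. The maps (4.1) converge to $a_rm_{\sigma\theta}$. Multiplying on the right by $a_{j_n\ell_n-T_n}\to a_{t-r}$ gives (1).

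For (2), take $\eta'=\eta/2$, with $\eta$ as in (3.1). Suppose that (2) fails along a subsequence, at points of modulus $e^{s_n}$ with $0\le s_n\le2\log n$. Since $s_n=o(K_n)$, a further subsequence of $T_n-s_n$ satisfies the hypothesis of (1), with the same $\theta$ and some $t'$. By (D1), the set $\Lambda(\rho,fm_{\sigma\theta}a_{t'})$ then has a point of modulus one with imaginary part at least $-\eta/2$. This contradicts (3.1). ∎

## 5. Joining two horocycles across a flat piece

In this section we prove Theorem 1.2. We twist twice. The first twist moves the two fold frames to different cuffs of a pair of pants. The second joins them.

**Lemma 5.1.** *Let $y_1,y_2$ be fold frames for a rational $\rho$. There is a sequence of rational $\rho_n\to\rho$ with the following properties.*

1. *The bending curves of $\rho_n$ on $S$ form a pants decomposition, and one pair of pants has three distinct cuffs.*
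2. *There are fold frames $y_{1,n},y_{2,n}$ on two different cuffs of this pair of pants, with $\nu(\rho_n,y_{i,n}v_s)\to\nu(\rho,y_iv_s)$ for all $s$ and $i=1,2$.*

*Proof.* Take a pants decomposition $Q$ of $S$ in which one pair of pants has three distinct cuffs. After applying a high power of a pseudo-Anosov map, every component of $Q$ crosses every bending curve of $\rho$ on $S$. Give these components weight one, choose any twist directions, and form $\rho_n$ as in §4.1.

It is enough to approximate a given fold frame $y$ by fold frames on the image of a given component of $Q$. After translating $y$ by $\Gamma_\rho$, its bending line is the image of a wall $B$. Choose a lift $L$ of the given component that crosses $B$, oriented so that it turns towards $y(0)$. Let $F=F^+$ be the region it leaves, and write $y=fm_{\sigma\theta}a_t$.

Let $h_n$ send $0$ and $\infty$ to the forward and backward endpoints of $L_n$, and send $\mathbb C_+$ to the middle support disc along $L_n$. Apply Lemma 4.1 to both orientations of $L$. The two endpoints have distinct limits, so after multiplying by elements of $A$ and passing to a subsequence, $h_n$ converges. Lemma 4.1 also gives the hypotheses of Lemma 4.2.

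Choose $j_n$ and $T_n$ as in Lemma 4.2, and put $g_n=h_na_{-T_n}$. This is a fold frame, and $g_n\to y$ modulo $\Gamma_{\rho_n}$. Limit points with $1\le|z|\le n^2$ are controlled by Lemma 4.2(2). Since $L_n$ has weight at least $1/n$, (3.1) shows that those with $|z|\ge n^2$ satisfy
$$\operatorname{Im}z\le-n^2\sin(1/2n)\to-\infty .$$
So Lemma 2.2 applies. ∎

**Lemma 5.2.** *Let $\rho$ be rational and bent on $S$ along a pants decomposition. Let $Y$ be a pair of pants with distinct cuffs $c_0,c_1,c_2$, and let $\ell_i$ be the length of $c_i$. For $i=1,2$, let $y_i$ be a fold frame on $c_i$, with angle $\theta_i$ from the side of $Y$. Suppose*
$$\ell_1/\ell_2\notin\mathbb Q,\qquad \theta_1\ell_1/(\theta_2\ell_2)\in\mathbb Q,\qquad d>0 .$$
*Then there are rational $\rho_n\to\rho$ and fold frames $g_n$ such that, for all $s$,*
$$\nu(\rho_n,g_nv_s)\to\nu(\rho,y_1v_s)+\nu(\rho,y_2v_{s+d}).$$

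*Proof.* **Step 1: the flat piece.** Choose positive even integers $q_1,q_2$ with
$$\theta_1\ell_1/q_1=\theta_2\ell_2/q_2=:\beta .$$
Put $q_0=\max\{q_1,q_2\}$, and $q_j=2$ for the other pants curves. By the Dehn–Thurston coordinates [PH], some integral multicurve $Q$ has these intersection numbers.

The numbers $q_0,q_1,q_2$ satisfy the strict triangle inequalities. So $Q\cap Y$ has arcs joining each pair of cuffs, and one component of $Y\setminus Q$ is a hexagon. Lift the hexagon to a region $F$. Its sides lie alternately on walls $B_0,B_1,B_2$ over $c_0,c_1,c_2$, and on lifts $L^{01},L^{12},L^{20}$ of components of $Q$. The line $L^{ij}=L^{ji}$ crosses $B_i$ and $B_j$.

Translate $y_i$ by $\Gamma_\rho$ so that its bending line is $B_i$. Since $c_1\ne c_2$, we can choose the twist directions so that lines leaving $F$ through $B_i$ turn towards $y_i(0)$, for both $i=1,2$. Form $\rho_n$ as in §4.1, and let $\ell_{i,n}$ be the translation length of $c_i$ under $\rho_n$.

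The three lines $L^{ij}$ bound a common complementary region of the lifts of $Q$. This property is preserved by $\tilde\tau_n$. So the bending lines $L^{ij}_n$ bound one flat piece of $\rho_n$. Let $D_n$ be its support disc.

Let $p_n^{ij}$ be the endpoint of $L_n^{ij}$ on the side of $B_i$. By Lemma 4.1, the two points $p^{ij}_n$ with a given $i$ converge to the same endpoint of $B_i$. Their distance from each other is $O(e^{-K_{i,n}\ell_{i,n}})$.

Define $h_n\in G$ by
$$h_n(\infty)=p_n^{01},\qquad h_n(0)=p_n^{10},\qquad h_n(\pm1)=p_n^{20},\qquad h_n(\mathbb C_+)=D_n .$$
The sign is dictated by orientation. We treat the sign $+$, the other case being its mirror image. The frames $h_n$ converge, because the three points have distinct limits. In the coordinate given by $h_n$, the three bending lines span the intervals
$$(-\infty,0),\qquad(\varepsilon_n,\,1-\varepsilon_n'),\qquad(1,X_n). \tag{5.1}$$
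Here $0<\varepsilon_n=O(e^{-K_{1,n}\ell_{1,n}})$ and $0<\varepsilon_n'=O(e^{-K_{2,n}\ell_{2,n}})$, while $X_n$ grows exponentially with $n$.

**Step 2: matching the two depths.** By Lemma 4.1, we may apply Lemma 4.2 to the frames $h_n$ at $B_1$, and to the frames $h_nu_1$ at $B_2$. In both cases $F^+=F$. Let $r_1,r_2$ be the resulting constants, and write $y_i=f_im_{\sigma_i\theta_i}a_{t_i}$.

Since $\ell_1/\ell_2$ is irrational, the diagonal flow on $\mathbb R/\ell_1\mathbb Z\times\mathbb R/\ell_2\mathbb Z$ is minimal. So for each $\epsilon>0$ there is $C$ such that every orbit segment of length $C$ is $\epsilon$-dense. For large $n$ the same holds, with $2\epsilon$, for the periods $\ell_{1,n},\ell_{2,n}$. Letting $\epsilon$ decrease slowly, we find $T_n=\beta n+o(n)$ and integers $j_{i,n}$ with
$$T_n-j_{i,n}\ell_{i,n}\to r_i-t_i\qquad(i=1,2).$$
Then $j_{i,n}\sim n\theta_i/q_i$, so $j_{i,n}/K_{i,n}\to\theta_i/w_i$. Lemma 4.2 gives, modulo $\Gamma_{\rho_n}$,
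$$h_na_{-T_n}\to y_1,\qquad h_nu_1a_{-T_n}\to y_2. \tag{5.2}$$
As $\theta_i<w_i$, we also have $\varepsilon_n,\varepsilon_n'\le e^{-T_n}$ for large $n$.

**Step 3: tilting.** Define a small angle $\vartheta_n>0$ by $e^{T_n}\sin\vartheta_n=d$, and put
$$g_n=h_na_{-T_n}m_{\vartheta_n},\qquad t_n^*=e^{T_n}\cos\vartheta_n .$$
For large $n$ we have $\vartheta_n<1/n$, so $g_n$ is a fold frame on $L_n^{01}$. Moreover
$$g_nu_{t_n^*}=h_nu_1a_{-T_n}m_{\vartheta_n}v_d .$$
By (5.2), condition (a) of Lemma 2.2 holds at the times $0$ and $t_n^*$, with limits $y_1$ and $y_2v_d$.

**Step 4: there are no other returns.** We check condition (b). The finite points of $\Lambda(\rho_n,g_n)$ are $z'=e^{T_n-i\vartheta_n}z$, with $z\in\Lambda(\rho_n,h_n)$. They satisfy $\operatorname{Im}z\le0$ and
$$\operatorname{Im}z'=t_n^*\operatorname{Im}z-d\operatorname{Re}z. \tag{5.3}$$
Put $\delta(z)=\min\{|z|,|z-1|\}$, and let $n$ be large.

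*Case 1: $\operatorname{Re}z\ge n$.* Then (5.3) gives $\operatorname{Im}z'\le-dn$.

*Case 2: $\operatorname{Re}z\le n$ and $\delta(z)\ge n^2e^{-T_n}$.* We claim that
$$\operatorname{Im}z\le-\delta(z)/(8n).$$
This is clear if $|\operatorname{Im}z|\ge\delta(z)/2$. Otherwise $\operatorname{Re}z$ lies in one of the intervals (5.1), at distance at least $\delta(z)/4$ from its endpoints. The corresponding bending line has weight at least $1/n$. Rotating $\mathbb C_+$ about it by $1/n$ therefore gives another support disc. This disc contains the triangle below the interval with base angles $1/(2n)$, or the analogous sector if the interval is $(-\infty,0)$. As $z$ lies outside the disc, the claim follows.

Since $-\operatorname{Re}z\le\delta(z)$, equation (5.3) now gives
$$\operatorname{Im}z'\le-\delta(z)\Big(\frac{t_n^*}{8n}-d\Big)\le-\frac n{10}.$$

*Case 3: $\delta(z)\le n^2e^{-T_n}$.* Then $z'$ equals $e^{-i\vartheta_n}\zeta$ or $t_n^*-id+e^{-i\vartheta_n}\zeta$, with $|\zeta|\le n^2$. Here $\zeta$ lies in $\Lambda(\rho_n,h_na_{-T_n})$ or $\Lambda(\rho_n,h_nu_1a_{-T_n})$, respectively. By Lemma 4.2(2), a bound on $|\operatorname{Im}z'|$ gives a bound on $|\zeta|$.

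So for bounded $|\operatorname{Im}z'|$ and large $n$, only Case 3 occurs, and $z'$ is within a bounded distance of $0$ or $t_n^*$. Lemma 2.2 completes the proof. ∎

*Proof of Theorem 1.2.* Write the two measures as $\nu(\rho,y_iv_{s_i})$, $i=1,2$. The set of pairs $(\rho,\mu)$ that are limits of fold measures is closed. We may therefore replace the data by arbitrarily close data.

By Lemma 5.1, we may assume that $y_1,y_2$ lie on cuffs $c_1,c_2$ as in Lemma 5.2.

Next we vary the weights of the bending curves. By (D2) and (D3), there are $\rho'$ arbitrarily near $\rho$, with the same bending curves, for which $\ell_1/\ell_2$ is irrational. Choose $y_i'$ near $y_i$ so that $y'_i(0),y'_i(\infty)$ are the endpoints of the corresponding bending line. The set $\Lambda(\rho',y_i')$ is invariant under a real dilation of bounded ratio, and is Hausdorff close to $\Lambda(\rho,y_i)$. It therefore satisfies (3.1) with $\eta/2$. So $y_i'$ is a fold frame, and its fold measures are close to those of $y_i$ by Lemma 2.2.

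Finally, we perturb $\theta_1$ so that $\theta_1\ell_1/(\theta_2\ell_2)$ is rational, and perturb $s_1$ so that $s_1\ne s_2$. After relabelling, $s_1<s_2$. Apply Lemma 5.2 with $s=s_1$ and $d=s_2-s_1$. ∎

# Part II: Generic invariant measures

## 6. Limits of fold measures

In this section we form the space of all limits of fold measures, and show that it contains the Burger–Roblin measures.

Let $\mathcal M$ be the Polish space of Radon measures on $G$. Put
$$\mathcal T=\{(\rho,c\nu):\rho\text{ rational},\ \nu\text{ a fold measure for }\rho,\ c>0\},$$
and let $\mathcal X$ be the closure of $\mathcal T$ in $\mathcal D\times\mathcal M$. Write $\mathcal X_\rho$ for the fiber over $\rho$. It is a closed cone.

Each $\mu\in\mathcal X_\rho$ is left $\Gamma_\rho$-invariant, right $U$-invariant, and supported on $\{g:g(\infty)\in\Lambda_\rho\}$, since these conditions pass to limits. We regard it as a $U$-invariant measure on $\mathcal E$.

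**Proposition 6.1.** *If $\rho$ is rational, then $\mathcal X_\rho$ contains every finite nonnegative combination of fold measures.*

*Proof.* We first show by induction that a sum $\nu_1+\dots+\nu_k$ of fold measures is a limit of single fold measures. Suppose $\nu_1+\dots+\nu_{k-1}$ is the limit of fold measures $\nu'_n$ for $\rho_n\to\rho$. By Proposition 3.1, $\nu_k$ is the limit of fold measures $\nu_n''$ for the same $\rho_n$. By Theorem 1.2, each $\nu_n'+\nu_n''$ is a limit of fold measures. A diagonal argument completes the induction.

Repeating terms and rescaling gives all rational coefficients. Taking limits gives the rest. ∎

**Proposition 6.2.** *For every $\rho\in\mathcal D$, the cone $\mathcal X_\rho$ contains $\mu^{\rm BR}$.*

*Proof.* First let $\rho$ be rational, with a fold frame $g$. For a bounded interval $I$ put
$$\nu_I=\int_I\nu(\rho,gv_s)\,ds .$$
This is a limit of Riemann sums, so it lies in $\mathcal X_\rho$ by Proposition 6.1.

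The frames $\Gamma_\rho h$ with $h(0),h(\infty)\in\Lambda_\rho$ form a compact set that meets every $N$-orbit in $\mathcal E$. Choose $\Phi\ge0$ in $C_c(\Gamma_\rho\backslash G)$, positive on this set. For any $\Psi\in C_c(\Gamma_\rho\backslash G)$, the function $|\Psi|$ is dominated on $\mathcal E$ by a finite combination of $N$-translates of $\Phi$. So there is $C=C(\Psi)$ such that
$$\nu_I(|\Psi|)\le C\,\nu_{I'}(\Phi), \tag{6.1}$$
where $I'$ is the $C$-neighborhood of $I$.

The function $P(T)=\nu_{[-T,T]}(\Phi)$ is positive and nondecreasing for $T>0$. By (3.2) it grows at most quadratically. Hence there are $T_k\ge2k$ with
$$P(T_k+k)/P(T_k-k)\to1 .$$
By (6.1), the measures $\nu_{[-T_k,T_k]}/P(T_k)$ are bounded on compact sets. Again by (6.1), translating them by a fixed $v_s$ changes their value on $\Psi$ by $o(1)$. A subsequential limit is thus an $N$-invariant Radon measure on $\mathcal E$, with value one on $\Phi$. By [Ro, Wi], it is a multiple of $\mu^{\rm BR}$.

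For general $\rho$, take rational $\rho_n\to\rho$. A limit of the Patterson–Sullivan probability measures of $\rho_n$ is a conformal measure for $\rho$ supported on $\Lambda_\rho$. By Sullivan [Su], such a measure and its dimension are unique. So the Patterson–Sullivan measures and the critical exponents converge. The formula for $\mu^{\rm BR}$ in Iwasawa coordinates [MO1, §1] shows that the Burger–Roblin measures converge too. ∎

## 7. Genericity of exotic measures

In this section we prove Theorems 1.3 and 1.1. We first describe a generic point of $\mathcal X$, and then pass to a generic fiber.

**Lemma 7.1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that, for $(\rho,\mu)\in\mathcal G$, the measure $\mu$ is nonzero, ergodic, and singular to $\mu b$ for all $b\in AN\setminus U$.*

*Proof.* Take $\varphi,\psi$ in a countable dense subset of $C_c(G)$, and $k\ge1$. Consider the set of $(\rho,\mu)\in\mathcal X$ for which some measure $\mu'\le\mu$, invariant under $\Gamma_\rho$ and $U$, satisfies
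$$|\mu'(\varphi)\mu(\psi)-\mu'(\psi)\mu(\varphi)|\ge1/k .$$
This set is closed, because measures dominated by a convergent sequence form a relatively compact set. It misses the dense set $\mathcal T$, since fold measures are ergodic. Every non-ergodic measure lies in one of these countably many closed, nowhere dense sets.

Next, exhaust $AN\setminus U$ by compact sets $C_k$. Consider the closed set of $(\rho,\mu)$ such that $\mu b=c\mu$ for some $b\in C_k$ and $c\in[1/k,k]$. We claim that it is nowhere dense.

By Proposition 6.1, the positive multiples of the measures
$$\mu=\nu(\rho,gv_s)+\epsilon\,\nu(\rho,gv_{s+1}),\qquad g\text{ a fold frame},\quad0<\epsilon<1,$$
form a dense subset of $\mathcal X$. An element of $g^{-1}\Gamma_\rho g\cap AN$ fixes $\infty$. By discreteness it also fixes $0$, so it lies in $A$. In particular, the two orbits in $\mu$ are distinct.

Suppose $\mu b=c\mu$ with $b\in AN$. Translation by $b$ rescales all orbit measures by the same factor. Since $\epsilon\ne1$, it must preserve each of the two orbits. Hence $b\in v_{-s}Av_sU$, so $b$ preserves the line $\operatorname{Im}z=-s$. Likewise it preserves the line $\operatorname{Im}z=-s-1$. Thus $b\in U$, which proves the claim.

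Let $\mathcal G$ be the complement of all these closed sets. For $(\rho,\mu)\in\mathcal G$ and $b\in AN\setminus U$, the measures $\mu$ and $\mu b$ are ergodic and not proportional. They are therefore mutually singular. ∎

**Lemma 7.2.** *For every $\rho$ in a residual subset of $\mathcal D$, the cone $\mathcal X_\rho$ is convex, and $\mathcal G$ meets it in a dense $G_\delta$ set.*

*Proof.* Let $p:\mathcal X\to\mathcal D$ be the projection. Fix a complete metric and a countable base $\mathcal B$ of nonempty open sets for $\mathcal X$. Write $\mathcal G=\bigcap_k\mathcal G_k$ with $\mathcal G_k$ open and dense.

For $O\in\mathcal B$, let $W(O)$ be the largest open subset of $\mathcal D$ whose rational points all lie in $p(O\cap\mathcal T)$. By Proposition 3.1, $W(O)$ contains $p(O\cap\mathcal T)$. Since $\mathcal T$ is dense in $\mathcal X$ and rational points are dense in $\mathcal D$,
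$$\overline{W(O)}=\overline{p(O)}. \tag{7.1}$$

Let $\mathcal B(O,k)$ consist of the sets $O'\in\mathcal B$ of diameter less than $1/k$ with $\overline{O'}\subset O\cap\mathcal G_k$. If $V\subset W(O)$ is open and nonempty, then $O\cap p^{-1}(V)$ is nonempty, so it contains some $O'\in\mathcal B(O,k)$. By (7.1), $W(O')$ meets $V$. Hence the sets
$$\overline{W(O)}\setminus W(O)\qquad\text{and}\qquad W(O)\setminus\bigcup_{O'\in\mathcal B(O,k)}W(O')$$
are nowhere dense. Let $\rho$ lie outside all of them. By (7.1), we then have $\rho\in W(O)$ whenever $O$ meets the fiber over $\rho$.

*Density.* Suppose $O_0\in\mathcal B$ meets this fiber. Choose inductively $O_k\in\mathcal B(O_{k-1},k)$ with $\rho\in W(O_k)$. These sets shrink to a point of $O_0\cap\mathcal G$. As $\rho\in\overline{p(O_k)}$ for all $k$, this point lies over $\rho$.

*Convexity.* Let $\mu_1,\mu_2\in\mathcal X_\rho$, and let $O_i\in\mathcal B$ be a small neighborhood of $(\rho,\mu_i)$. The open set $W(O_1)\cap W(O_2)$ contains $\rho$, so it contains a rational point $\rho'$. Choose $(\rho',\mu_i')\in O_i\cap\mathcal T$. By Proposition 6.1, $(\rho',\mu_1'+\mu_2')\in\mathcal X$. Shrinking the $O_i$ gives $\mu_1+\mu_2\in\mathcal X_\rho$. ∎

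*Proof of Theorem 1.3.* Let $\rho$ be as in Lemma 7.2. The closed convex cone $\mathcal X_\rho$ contains $\mu^{\rm BR}$, by Proposition 6.2.

Let $V$ be an open set meeting $\mathcal E$. The condition $\mu(V)>0$ is open in $\mathcal X_\rho$. It is also dense, since we may add a small multiple of $\mu^{\rm BR}$. So the measures with support $\mathcal E$ form a dense $G_\delta$ set. Intersect this set with $\mathcal G$.

The resulting measures are ergodic and satisfy conditions (2) and (3) of the definition. An ergodic measure that is not conservative is carried by a single orbit. If it is Radon, that orbit is closed, so the support is not $\mathcal E$. Hence our measures are conservative, and therefore exotic. ∎

*Proof of Theorem 1.1.* Keep the same $\rho$. If $\mu$ is exotic, its translates $\mu v_s$ are exotic and pairwise singular.

The convex cone $\mathcal X_\rho$ contains two non-proportional measures, so its non-ergodic elements are dense. Any compact set of ergodic measures therefore meets $\mathcal X_\rho$ in a closed, nowhere dense set. The exotic measures are residual in $\mathcal X_\rho$. By Baire's theorem, countably many such compact sets cannot cover them. ∎
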